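\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Oc}{\mathcal O}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}

\title[Stable exponential blowup for the harmonic map heat flow]{Stable type II blowup at an exponential rate for the harmonic map heat flow in every supercritical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the harmonic map heat flow from the torus $\T^d$, $d\ge3$, into an explicit family $N_m$ of real analytic convex hypersurfaces of $\R^4$, whose first member is the round sphere. For $m$ large, we find an open set of smooth initial data, subject to no symmetry, whose solutions blow up at a finite time $T$ with
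$$\|\nabla u(t)\|_{L^\infty}\ge\exp\big((T-t)^{-c_0m}\big).$$
Type II blowup can therefore be stable in the dimensions $3\le d\le6$, and a stable blowup rate need not be bounded by any power of $(T-t)^{-1}$, even for an analytic target.
\end{abstract}

\maketitle

\section{Introduction.}

Let $N$ be a closed submanifold of a Euclidean space and $\T^d=(\R/2\pi\mathbb Z)^d$. We consider the harmonic map heat flow
\begin{equation}\label{eq}
\p_tu-\Delta u=\Upsilon(u)(\nabla u,\nabla u),\qquad u(0)=u_0:\T^d\to N,
\end{equation}
where $\Upsilon$ is the second fundamental form. We view solutions as periodic maps on $\R^d$. The problem is energy supercritical for $d\ge3$, and smooth solutions may then blow up at a finite time $T$ \cite{CG,CD}. The blowup is of type I if $\sqrt{T-t}\,\|\nabla u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise. We call $(x,T)$ a singular point if $\nabla u$ is unbounded in each of its neighborhoods.

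In the critical dimension $d=2$, type II solutions with values in $\Sp^2$ were constructed by Rapha\"el and Schweyer \cite{RS}, and without symmetry by D\'avila, del Pino and Wei \cite{DDW}. Their rates are powers of $T-t$ with logarithmic corrections.

For $d\ge3$, most of what is known concerns corotational maps $\R^d\to\Sp^d$. When $d\ge7$ there is no corotational self-similar blowup \cite{BW}. Type II solutions with quantized power rates were predicted by Biernat \cite{B} and constructed in \cite{BS,GIN}. Ghoul \cite{G} treated the borderline dimension $d=7$, where the concentration scale is $\sqrt{T-t}/|\log(T-t)|$ and the blowup is stable in the corotational class. He also pointed out that the existence of type II solutions was open for $3\le d\le6$.

In that range, Du \cite{Du} excludes type II blowup for rotationally symmetric maps from a ball to the round sphere, and there is a self-similar solution which is stable under corotational perturbations \cite{BDS,AKS}. See \cite{GKS,W} for stable blowup with other targets. D\'avila, del Pino, Pesce and Wei \cite{DDPW} obtained a type II solution in dimension three, which blows up along a circle under axial symmetry.

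These results raise two questions. Can type II blowup be stable, under all perturbations, in low supercritical dimensions? Is the blowup rate always bounded by a power of $(T-t)^{-1}$, at least for stable blowup and analytic targets? We show that the answers are yes and no, respectively.

For an integer $m\ge1$, let $N_m$ be the completion, by two poles $h=\pm1$, of
\begin{equation}\label{target}
(h,\omega)\in(-1,1)\times\Sp^2,\qquad \mathbf g_m=\frac{m^2\,dh^2}{1-h^{2m}}+(1-h^{2m})\,\mathbf g_{\Sp^2}.
\end{equation}
This is a real analytic three-sphere of nonnegative curvature, which we realize as a convex hypersurface of revolution in $\R^4$. The manifold $N_1$ is the round sphere. We call $h$ the height and $\{h=0\}=\Sp^2$ the equator. A \emph{hedgehog} is a translate of one of the singular harmonic maps into the equator
$$\Omega_L(y)=\frac{Ly}{|Ly|},\qquad L:\R^d\to\R^3\ \text{linear},\quad LL^{T}=\mathrm{Id}.$$
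Its singular set, an affine space of dimension $d-3$, is called its spine. Our main result is the following.

\begin{theorem}[Stable type II blowup at an exponential rate]\label{main}
Let $d\ge3$. There exist $m_0$ and $c_0>0$, depending only on $d$, such that for all $m\ge m_0$ and $0<\kappa\le\frac1{10}$ there is a nonempty set $\Oc\subset C^\infty(\T^d,N_m)$, open in the $C^1$ topology, with the following properties. For every $u_0\in\Oc$:

$(i)$ (Blowup rate) The solution of \eqref{eq} blows up at a finite time $T$, and for all $t$ close to $T$,
\begin{equation}\label{rate}
\|\nabla u(t)\|_{L^\infty}\ge\exp\big((T-t)^{-c_0m}\big).
\end{equation}

$(ii)$ (Profile) For every singular point $(x,T)$ and every $R\le\sqrt T/2$, there is $L$ such that $u_R(y,s)=u(x+Ry,T+R^2s)$ satisfies
\begin{equation}\label{DR}
|u_R-\Omega_L|+|\nabla u_R-\nabla\Omega_L|\le\kappa\quad\text{for}\quad \tfrac12\le|Ly|\le2,\ \ |y|\le4,\ \ -2\le s\le-1.
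\end{equation}

$(iii)$ If $d=3$, there is exactly one singular point.
\end{theorem}

\begin{remark}
To our knowledge, this is the first open set of type II solutions in dimensions $3\le d\le6$, for any target. It also seems to be the first finite time blowup of \eqref{eq} with an analytic target which is faster than every power. Very degenerate singularities have been produced for related problems by adapting a smooth, non-analytic metric to one solution \cite{Si,Ts,JLY}. Here the metric is explicit and analytic, and the behavior persists under perturbation of the data.
\end{remark}

\begin{remark}
The exponential comes from the degeneracy of the equator. Near a hedgehog and at equilibrium, the height formally obeys $r\p_rh\approx-\frac2mh^{2m-1}$. A height $\alpha$ at scale $R$ thus reaches a pole only at a scale of about $R\exp(-c\alpha^{2-2m})$. Logarithmic convergence of this kind is known for isolated singularities of harmonic maps, from the work of Adams and Simon \cite{AS} and of Gulliver and White \cite{GW}. Taking $\alpha\approx T-t$ suggests that the exact exponent in \eqref{rate} is $2m-2$. We do not prove this, nor any upper bound on the rate. The theorem says nothing about the round target $N_1$.
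\end{remark}

\noindent- \textbf{Notation.} We write $X=(x,t)$, $|X|=\max(|x|,|t|^{1/2})$ and $P_R(X)=B_R(x)\times(t-R^2,t]$. Cylinders are always intersected with the domain of the solution. The Hausdorff measure and content for this parabolic distance are $\Hc^s$ and $\Hc^s_\infty$; on a time slice they are the usual ones. The heat kernel is $G_\sigma(x)$, and $\fint$ denotes an average. We write $h$ for $h\circ u$. The constants $c,C$ depend only on $d$, unless a subscript indicates otherwise.

\medskip
\noindent- \textbf{Strategy of the proof.} We use no approximate solution and no spectral analysis.

$(i)$ \textit{Small entropy.} The hedgehog has Gaussian density $1$, while a bubble concentrating in codimension two costs at least $4/3$. Below the level $5/4$, the inverse of the regularity scale is therefore bounded in $L^{5/2}$, uniformly in $m$.

$(ii)$ \textit{The height.} The function $h$ solves a scalar heat equation whose potential is of size $1/m$. At any point, either $h$ has a sign nearby, and then the point is regular, or $h$ vanishes in the mean at a power rate. Since the source is of high order in $h$, exponentially many scales separate a small height from a pole.

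$(iii)$ \textit{The trapped regime.} A flow into the equator which has entropy at most $1$ and carries a topological defect is a hedgehog. This rigidity keeps the defect near the singular point at all scales. The smooth solution must then visit a pole near that point at all times, and \eqref{rate} follows from $(ii)$.

The compactness methods are classical. Dimension reduction is due to Federer and, for flows, to White \cite{Wh}. The extraction of bubbles follows Lin \cite{L} and Lin and Wang \cite{LW}. Integral bounds on the regularity scale go back to Cheeger, Haslhofer and Naber \cite{CHN}. Since we need constants which are uniform in the target, we include the proofs.

The paper is organized as follows. Section \ref{s2} describes the targets and the flows of small entropy. Section \ref{s3} controls the height. In Section \ref{s4} we choose the initial data and prove Theorem \ref{main}. The dimension reduction is carried out in the Appendix.

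\section{Flows of small entropy.}\label{s2}

\subsection{Structure of the target.}

\begin{lemma}[Geometry of $N_m$]\label{geom}
$(i)$ We have $|dh|\le1/m$ and $\nabla^2h=-\frac1mh^{2m-1}\mathbf g_m$.

$(ii)$ The sectional curvatures lie between $0$ and $1+h^{2m-2}$.

$(iii)$ Every pointed sequence $(N_{m_n},y_n)$ subconverges smoothly to some $N_m$, to the cylinder $\R\times\Sp^2$, or to the cigar
$$\frac{d\eta^2}{1-e^{-2\eta}}+(1-e^{-2\eta})\,\mathbf g_{\Sp^2},\qquad \eta\ge0 .$$
\end{lemma}

\begin{proof}
Let $g=(1-h^{2m})^{1/2}$ and let $\psi$ be the arclength along meridians. Then $\mathbf g_m=d\psi^2+g^2\mathbf g_{\Sp^2}$, $h_\psi=g/m$ and $g_\psi=-h^{2m-1}$, which gives $(i)$. The extremal curvatures are
$$-\frac{g_{\psi\psi}}g=\Big(2-\frac1m\Big)h^{2m-2},\qquad \frac{1-g_\psi^2}{g^2}=\frac{1-h^{4m-2}}{1-h^{2m}},$$
and $(ii)$ follows. Near a pole, in the coordinates $g\omega\in\R^3$, the metric is $(1-g^2)^{\frac1m-2}dg^2+g^2\mathbf g_{\Sp^2}$. It is analytic and converges as $m\to\infty$. Away from the poles we use the coordinate $mh$, and note that $h^{2m}=(1-\eta/m)^{2m}$ for $\eta=m(1-|h|)$. This proves $(iii)$.
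\end{proof}

By $(i)$, every solution of \eqref{eq} with values in $N_m$ satisfies
\begin{equation}\label{heq}
\p_th-\Delta h=\frac1m\,h^{2m-1}|\nabla u|^2 .
\end{equation}

\begin{lemma}[Cost of a bubble]\label{bubble}
Let $N$ be the cylinder, the cigar, or $N_m$ with $m\ge2$. Every nonconstant harmonic map $v:\R^2\to N$ satisfies $\int|\nabla v|^2\ge16\pi/3$.
\end{lemma}

\begin{proof}
We may assume that the energy is finite. On the cigar, $\Delta\eta(v)=e^{-2\eta}|\nabla v|^2$ and $\nabla\eta(v)\in L^2$. Testing with a cutoff at scale $R\to\infty$ shows that $v$ is constant. On the cylinder, the $\R$ component is harmonic with gradient in $L^2$, hence constant, and the energy is at least $8\pi$.

For $N_m$, the map $v$ extends to a conformal branched minimal sphere \cite{SU}, with area element $dA=\frac12|\nabla v|^2dx$ and area $A$. We multiply \eqref{heq} by $h$ and use conformality:
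$$\frac1m\int h^{2m}|\nabla v|^2=\int|\nabla h|^2\le\frac1{2m^2}\int|\nabla v|^2 .$$
By H\"older's inequality, $\int h^{2m-2}dA\le(2m)^{\frac1m-1}A\le A/2$. The Gauss equation, the Gauss--Bonnet formula and Lemma \ref{geom}$(ii)$ now give $4\pi\le\frac32A$.
\end{proof}

\subsection{Monotonicity and limit flows.}
A \emph{flow} is a smooth, spatially periodic solution on $\R^d\times[0,T)$, $T<\infty$, with values in some $N_m$, $m\ge2$. The period is arbitrary, and we allow translations in time. For $0\le t-R^2<T$, set
$$F(X,R)=R^2\int|\nabla u(y,t-R^2)|^2G_{R^2}(x-y)\,dy .$$
Struwe's monotonicity formula \cite{St} states that
\begin{equation}\label{mono}
F(X,R_2)-F(X,R_1)=\int_{t-R_2^2}^{t-R_1^2}\!\!\int\frac{|2(s-t)\p_su+(y-x)\cdot\nabla u|^2}{2(t-s)}\,G_{t-s}(x-y)\,dy\,ds .
\end{equation}
The \emph{entropy} of the flow is the supremum of $F(X,R)$ over all $X$ and all $R^2\le T$. A flow is \emph{admissible} if its entropy is at most $5/4$. This notion is invariant under parabolic rescaling, and it implies
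\begin{equation}\label{morrey}
\int_{B_R(x)}|\nabla u(t)|^2\le CR^{d-2}\qquad\text{for }R^2\le T.
\end{equation}

We use the small energy regularity theorem of \cite{St} in two forms. There is $\e_0>0$ such that, for admissible flows:

\smallskip
\noindent(R1) If $F(X,R)<\e_0$ and $R^2\le T$, then $|\nabla u(Y)|\le C/R$ for $|Y-X|\le cR$.

\noindent(R2) If $F((x,\sigma),\sqrt\sigma)\le\delta<\e_0$ for all $\sigma\in[t/2,2t]$, then $|\nabla u(x,t)|^2\le C\delta/t$.
\smallskip

\noindent The proof of (R1) uses only \eqref{mono}, \eqref{morrey} and the Bochner inequality $(\p_t-\Delta)|\nabla u|^2\le C|\nabla u|^4$. By Lemma \ref{geom}$(ii)$, its constants do not depend on $m$. Statement (R2) follows from (R1), the Bochner inequality and the mean value inequality. By (R1), a point $X=(x,T)$ is singular if and only if $F(X,R)\ge\e_0$ for all $R\le\sqrt T$.

We also recall that, for $e\in\R^d$,
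\begin{equation}\label{cons}
\p_t|\nabla u|^2=2\,\mathrm{div}(\p_tu\cdot\nabla u)-2|\p_tu|^2,\qquad
\p_e|\nabla u|^2=2\,\mathrm{div}(\p_eu\cdot\nabla u)-2\,\p_tu\cdot\p_eu .
\end{equation}

\begin{definition}[Limit flow]
A limit flow on an open interval $I$ is a sequence of admissible flows $u_n$, with targets $N_{m_n}$, such that each compact subinterval of $I$ lies in the time interval of $u_n$ for $n$ large, and such that
$$|\nabla u_n|^2dx\,dt\rightharpoonup\mu,\qquad|\p_tu_n|^2dx\,dt\rightharpoonup\nu\qquad\text{as Radon measures on }\R^d\times I .$$
\end{definition}

By \eqref{morrey} and \eqref{cons}, this convergence always holds along a subsequence. For $t\le\sup I$ and $t-4R^2>\inf I$, the averages
$$\Theta_n(X,R)=\frac1{\log2}\int_R^{2R}F_n(X,r)\,\frac{dr}r$$
converge locally uniformly to a continuous function $\Theta(X,R)$. This function depends only on $\mu$ and is nondecreasing in $R$. We define the density and the singular set by
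$$\theta(X)=\lim_{R\to0}\Theta(X,R),\qquad S=\{X\in\R^d\times I:\ \theta(X)\ge\e_0\}.$$
The set $S$ is closed in $\R^d\times I$. By (R1), the gradients $\nabla u_n$ are locally uniformly bounded off $S$, and $\theta=0$ there. By \eqref{cons}, if $\p_tu_n\to0$ in $L^2_{loc}$, then $\mu$ is invariant under time translations. If in addition $\p_eu_n\to0$ in $L^2_{loc}$, then $\mu$ is invariant in the direction $e$.

If $\theta(X)\ge\e_0$, then \eqref{morrey} shows that $\mu\big(B_{CR}(x)\times(t-4R^2,t-R^2)\big)\ge cR^d$ for all small $R$. The whole layer $(t-4R^2,t-R^2)$ has local mass $O(R^2)$. A Vitali covering thus gives, for each $t\in(\inf I,\sup I]$,
\begin{equation}\label{slice}
\{x:\ \theta(x,t)\ge\e_0\}\ \text{ has locally finite $\Hc^{d-2}$ measure.}
\end{equation}

The following statement is proved in the Appendix.

\begin{proposition}[Dimension reduction]\label{dimred}
Every limit flow satisfies $\Hc^{d-\frac12}(S)=0$. If moreover $m_n$ is constant and $h\circ u_n\to0$ in $L^1_{loc}$, then $\theta\ge1$ at $\Hc^{d-1}$-almost every point of $S$.
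\end{proposition}

\subsection{The regularity scale.}
For a flow $u$ and $0<t<T$, let $\rho(X)$ be the supremum of the $r\le\sqrt t$ such that $|\nabla u|\le1/r$ on $P_r(X)$. We set $\rho_R=\min(\rho,R)$.

\begin{proposition}[Uniform integrability]\label{Lp}
For every admissible flow and every cylinder with $4R^2\le t<T$,
\begin{equation}\label{52}
\fint_{P_R(X)}\Big(\frac R{\rho_R}\Big)^{5/2}\le C .
\end{equation}
\end{proposition}

\begin{proof}
For $T'<T$, let $A(u,T')<\infty$ be the supremum of the left-hand side over all such cylinders with $t\le T'$. Suppose that $A_n=A(u_n,T_n')\to\infty$. Choose cylinders on which the value is at least $A_n/2$, and rescale them to $P_1(0)$. We obtain a limit flow on $(-4,0)$.

By Proposition \ref{dimred} and \eqref{slice}, the compact set $\{\theta\ge\e_0\}\cap\overline{P_1(0)}$ is $\Hc^{d-\frac12}$-null. Given a small $\delta>0$, we can thus cover a relative neighborhood of it by finitely many cylinders $P_{r_i}(X_i)$ with $-2\le t_i\le0$ and $\sum r_i^{d-1/2}\le\delta$. On the rest of $P_1(0)$, (R1) bounds $\rho$ from below, uniformly for large $n$. Since $\rho_1\ge\rho_{r_i}$, we get
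$$\frac{A_n}2\le O(1)+CA_n\sum_ir_i^{d+2-\frac52}\le O(1)+C\delta A_n\qquad\text{as }n\to\infty.$$
This is a contradiction if $\delta$ is small.
\end{proof}

Consider now a limit flow for which $m_n$ is constant. Along a subsequence, $u_n$ converges smoothly off $S$ to a solution $u$, which we call the limit map. By \eqref{52}, $\nabla u_n\to\nabla u$ strongly in $L^2_{loc}$, so that $\mu=|\nabla u|^2dx\,dt$.

Suppose that $u$ takes its values in the equator. We say that it \emph{carries a defect} if there are Euclidean coordinates $x=(x',z)\in\R^3\times\R^{d-3}$, a radius $r$, and a nonempty open set $U\subset\R^{d-3}\times I$, with the following property. For each $(z,t)\in U$, the sphere $\{|x'|=r\}\times\{(z,t)\}$ does not meet $S$, and $u$ has nonzero degree on it.

A harmonic map $w:\Sp^2\to\Sp^2$ is conformal or anticonformal, and its energy is $8\pi|\deg w|$. A direct computation then shows that the static flow $w(x'/|x'|)$ satisfies
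\begin{equation}\label{conedens}
\Theta(X,R)=|\deg w|\qquad\text{whenever }x'=0 .
\end{equation}

\begin{proposition}[Rigidity of the hedgehog]\label{rigid}
Consider a limit flow with $m_n$ constant, $h\circ u_n\to0$ in $L^1_{loc}$, and $\Theta\le1$. If $u$ carries a defect, then $u$ is a static hedgehog on $\R^d\times I$.
\end{proposition}

\begin{proof}
\textbf{Step 1: Self-similarity about many points.} For each $(z,t)\in U$, the ball $\{|x'|<r\}\times\{(z,t)\}$ meets $S$, since otherwise the degree would vanish. The projection $(x',z,t)\mapsto(z,t)$ sends $\Hc^{d-1}$-null sets to Lebesgue null sets. By Proposition \ref{dimred}, the set $S_1=\{\theta=1\}$ therefore projects onto almost all of $U$. For $Y=(y,s)\in S_1$ we have $\Theta(Y,\cdot)\equiv1$, and \eqref{mono} gives
$$D_Yu=0\ \text{ for }t<s,\qquad\text{where}\quad D_Y=2(t-s)\p_t+(x-y)\cdot\nabla .$$

\textbf{Step 2: Symmetries.} Choose $Y_0,\dots,Y_{d-2}\in S_1$ whose projections are affinely independent points of $U$. Off $S$ and before all the times $s_i$, the map $u$ is annihilated by
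$$Z_i=D_{Y_0}-D_{Y_i}=2(s_i-s_0)\p_t+(y_i-y_0)\cdot\nabla$$
and by $[Z_i,D_{Y_0}]=4(s_i-s_0)\p_t+(y_i-y_0)\cdot\nabla$. Hence $u$ is static, invariant along a subspace $V$ with $\dim V\ge d-3$, and homogeneous of degree zero about $y_0$. Since $D_{Y_0}u=0$, this holds for all $t<s_0$.

For these times the set $S$ has the same symmetries. As $\Hc^{d-1/2}(S)=0$, we must have $\dim V=d-3$, and the time slices of $S$ equal $y_0+V$. In suitable coordinates, $u=w(x'/|x'|)$ with $w$ smooth and harmonic. By \eqref{conedens}, $|\deg w|=1$, so $w$ is a M\"obius map.

The function $\Theta(\cdot,R)$ attains its maximum $1$ on the spine. Differentiating in $x'$ gives $\int_{\Sp^2}|\nabla w|^2\,\omega\,d\omega=0$. For a M\"obius map which is not an isometry, $|\nabla w|^2$ is a strictly monotone function of a linear coordinate, and this integral is not zero. Thus $w$ is an isometry, as in \cite{BCL}, and $u$ is a hedgehog for $t<s_0$.

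\textbf{Step 3: Continuation.} Let $t_*$ be the supremum of the times before which $u$ is a static hedgehog. If $t_*<\sup I$, then $\theta(x,t_*)=0$ for $x$ off the spine. Since $S$ is closed, $u$ carries a defect with $U\subset\{t>t_*\}$. Steps 1 and 2 then contradict the definition of $t_*$.
\end{proof}

\section{Control of the height.}\label{s3}

Throughout this section $u$ is an admissible flow with values in $N_m$. The constant $m_0=m_0(d)$ will be increased finitely many times, and we assume $m\ge m_0$.

\subsection{Subsolutions.}

\begin{lemma}[Estimate of the source]\label{sub}
There is $C_*\ge1$ such that the following holds with $q=\lfloor m/(2C_*)\rfloor$. Let $R^2\le t\le T$, and let $v\ge0$ be a bounded, locally Lipschitz weak solution of
\begin{equation}\label{subsol}
\p_tv-\Delta v\le\frac1m|\nabla u|^2v\qquad\text{in }P_R(X).
\end{equation}
Then for $1\le j\le q$,
\begin{equation}\label{source}
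R^2\fint_{P_{R/2}(X)}|\nabla u|^2v^j\le\Big(C\fint_{P_R(X)}v\Big)^j .
\end{equation}
\end{lemma}

\begin{proof}
By scaling and approximation we may take $R=1$ and $t<T$. Let $0<\gamma\le\frac12$.

\textbf{Step 1: A potential estimate.} We claim that if $P_{2r}(Y)\subset P_1(X)$, then
\begin{equation}\label{pot}
\int_{P_r(Y)}|Y-Z|^{-d}\rho_r(Z)^{-2-\gamma}\,dZ\le\frac C\gamma\,\rho_r(Y)^{-\gamma}.
\end{equation}
On $P_{\rho_r(Y)/2}(Y)$ we have $\rho_r\ge\rho_r(Y)/2$, so this region contributes at most $C\rho_r(Y)^{-\gamma}$. By \eqref{52} and H\"older's inequality, a dyadic shell of radius $l\in[\rho_r(Y)/2,r]$ contributes at most $Cl^{-\gamma}$. Summing over the shells gives \eqref{pot}.

\textbf{Step 2: A pointwise bound.} For $Y\in P_1(X)$, let $\delta=\delta(Y)$ be the largest radius such that $P_\delta(Y)\subset P_1(X)$. Set
$$M=\sup_{Y\in P_1(X)}\ \delta^{d+2}\big(\rho_\delta(Y)/\delta\big)^\gamma\,v(Y)<\infty .$$
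Fix $Y$ and let $r=\delta(Y)/2$. On $P_r(Y)$ we have $r\le\delta\le3r$, hence $v\le CMr^{-d-2}(r/\rho_r)^\gamma$. Let $v_1\ge0$ be the heat potential of $\frac1m|\nabla u|^2v\,\mathbf 1_{P_r(Y)}$. The function $v-v_1$ is subcaloric in $P_r(Y)$, so
$$v(Y)\le v_1(Y)+C\fint_{P_r(Y)}v .$$
The heat kernel is bounded by $C|Y-Z|^{-d}$, and $|\nabla u|\le1/\rho_r$. Thus \eqref{pot} gives
$$M\le\frac C{m\gamma}M+C\int_{P_1(X)}v .$$
We take $\gamma=C_*/m$, with $C_*$ so large that the first term on the right can be absorbed. It follows that $v\le C\rho_1^{-\gamma}\fint_{P_1(X)}v$ on $P_{1/2}(X)$. Since $2+j\gamma\le\frac52$, the bound \eqref{source} follows from \eqref{52}.
\end{proof}

\begin{lemma}[Dependence on the initial height]\label{init}
Assume that $T=1$, and let $\varphi(x)=\exp(-\sqrt{1+|x|^2})$. For every constant $\bar h\in[0,1]$,
$$\sup_{t<1}\int(\bar h-h(t))^+\varphi\le C\Big(\int(\bar h-h(0))^+\varphi\Big)^{1/2}.$$
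\end{lemma}

\begin{proof}
The function $v=(\bar h-h)^+$ dominates $h^-$, so it satisfies \eqref{subsol} by \eqref{heq}. Choose $C'$ with $\Delta\varphi\le C'\varphi$, and let $y(t)$ be the supremum of $e^{-C's}\int v(s)\varphi$ over $s\le t$, $s<1$. By \eqref{morrey}, $y(t_0)\le y(0)+Ct_0$ for all $t_0\le1$.

For $t\le\frac12$, we cover $\R^d\times(t,2t]$ by cylinders of radius $\sqrt t/2$, whose doubles have bounded overlap and lie in $\R^d\times(0,2t]$. Applying \eqref{source} with $j=1$ to each of them yields
$$y(2t)\le y(t)+\frac Cm\,y(2t),$$
so that $y(2t)\le\sqrt2\,y(t)$. Hence $y(1)\le Ct_0^{-1/2}(y(0)+t_0)$ for all dyadic $t_0\le1$. We conclude by optimizing in $t_0$, using $y(0)\le C$.
\end{proof}

\subsection{Passing from one scale to the next.}
For $R^2\le t\le T$, we introduce the mean and the mean oscillation of the height,
$$a(X,R)=\fint_{P_R(X)}h,\qquad o(X,R)=\fint_{P_R(X)}|h-a(X,R)| .$$

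\begin{lemma}[One step]\label{step}
There is $C_1\ge1$ such that the following holds for $0<\tau\le\frac14$. Let $(a,o)$ and $(a',o')$ be the above quantities at $(X,R)$ and at $(X,\tau R)$. Then
\begin{equation}\label{one}
|a'-a|\le C_1o+C_\tau\sigma,\qquad o'\le C_1\tau\,o+C_\tau\sigma,
\end{equation}
where
\begin{equation}\label{sig}
\sigma\le\frac1m\min\Big\{C(|a|+o),\ \big(C(|a|+o)\big)^q\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\frac{R^2}m\fint_{P_{R/2}(X)}|h|^{2m-1}|\nabla u|^2$. We have $|h|\le1$ and $q\le2m-1$, and $|h|$ satisfies \eqref{subsol}. So \eqref{sig} follows from \eqref{source}.

Let $h_1$ be the heat potential of the right-hand side of \eqref{heq}, restricted to $P_{R/2}(X)$. Then $\fint_{P_{R/2}(X)}|h_1|\le C\sigma$, and $h_0=h-h_1$ is caloric in $P_{R/2}(X)$. By interior estimates, on $P_{\tau R}(X)$ we have $|h_0-a|\le C(o+\sigma)$ and $\mathrm{osc}\,h_0\le C\tau(o+\sigma)$. This gives \eqref{one}.
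\end{proof}

We now fix $\tau\le\frac1{16}$ such that $C_1\tau\le\frac12\sqrt\tau$, and we set
$$\kappa_0=\frac1{4C_1},\qquad\kappa_1=2^{-d-5}\kappa_0 .$$
By \eqref{sig}, we can increase $m_0$ so that
\begin{equation}\label{small}
C_\tau\sigma\le\tfrac14\kappa_1\sqrt\tau\,(|a|+o).
\end{equation}

\begin{proposition}[The height vanishes at singular points]\label{vanish}
If $X=(x,T)$ is a singular point, then
\begin{equation}\label{decay}
\fint_{P_R(X)}|h|\le C\Big(\frac R{\sqrt T}\Big)^{1/2}\qquad\text{for all }R\le\sqrt T .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: An invariant cone.} Suppose that $a>0$ and $o\le\kappa_0a$ on some cylinder. By \eqref{one} and \eqref{small}, we have $a'\ge a/2$ and $o'\le\kappa_0a/2\le\kappa_0a'$. The condition thus propagates to all the scales $\tau^jR$. If the center $Y$ of the cylinder has time less than $T$, then $h(Y)\ge0$ by continuity.

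\textbf{Step 2: The mean never dominates at $X$.} We claim that $o(X,R)\ge\kappa_1|a(X,R)|$ for all $R\le\sqrt T$. Suppose not. Since $h\mapsto-h$ is an isometry, we may assume that $a(X,R)>0$. For $Y\in P_{R/2}(X)$ we have $P_{R/2}(Y)\subset P_R(X)$, hence
$$|a(Y,R/2)-a(X,R)|\le2^{d+2}o(X,R),\qquad o(Y,R/2)\le2^{d+3}o(X,R).$$
So Step 1 applies at $(Y,R/2)$. It follows that $h\ge0$ and $h\not\equiv0$ in $P_{R/2}(X)$. By \eqref{heq}, $h$ is supercaloric there. It is therefore bounded from below by some $\delta>0$ on a smaller cylinder $P_{2r}(X)$.

Let $\chi$ be a cutoff supported in $B_{2r}(x)$ and equal to $1$ on $B_r(x)$. By \eqref{heq}, as $t\to T$,
$$\frac d{dt}\int\chi\,h\,G_{T-t}(x-\cdot)\ge\frac{\delta^{2m-1}}m\int\chi|\nabla u|^2G_{T-t}(x-\cdot)-O(1)\ge\frac{\delta^{2m-1}}m\,\frac{\e_0}{T-t}-O(1).$$
In the last inequality we used \eqref{morrey} and the fact that $X$ is singular. This contradicts $|h|\le1$.

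\textbf{Step 3: Decay.} By Step 2 and \eqref{small}, we have $C_\tau\sigma\le\frac12\sqrt\tau\,o$ at every scale centered at $X$. Thus $o'\le\sqrt\tau\,o$. Iterating from $R=\sqrt T$, and using $|a|\le o/\kappa_1$ once more, we obtain \eqref{decay}.
\end{proof}

\begin{proposition}[Poles are exponentially concentrated]\label{pole}
There are $\alpha_m,c_m>0$ such that the following holds. Let $Y=(y,t)$ with $R^2\le t<T$. If $|h(Y)|=1$ and $\fint_{P_R(Y)}|h|\le\alpha\le\alpha_m$, then
$$\rho(Y)\le CR\exp\big(-c_m\alpha^{1-q}\big).$$
\end{proposition}

\begin{proof}
Let $b_j=|a(Y,\tau^jR)|+2C_1o(Y,\tau^jR)$. Since $2C_1\tau\le1$, Lemma \ref{step} gives
$$b_{j+1}\le b_j+C_mb_j^q,\qquad b_0\le b:=(1+4C_1)\alpha .$$
Therefore $b_j\le2b$ for all $j\le J:=\lfloor c_m\alpha^{1-q}\rfloor$. For $\alpha_m$ small, this implies $|a(Y,\tau^JR)|<\frac12$.

On $P_{\rho(Y)/2}(Y)$ we have $|\nabla h|\le\rho(Y)^{-1}$ and $|\p_th-\Delta h|\le\rho(Y)^{-2}$. If $\rho(Y)\ge C\tau^JR$ with $C$ large, parabolic estimates give $|h-h(Y)|\le\frac12$ on $P_{\tau^JR}(Y)$. This contradicts the bound on the mean. Hence $\rho(Y)<C\tau^JR$.
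\end{proof}

\section{The trapped regime and proof of Theorem \ref{main}.}\label{s4}

From now on $m\ge m_0$ is fixed.

\subsection{Preparation of the initial data.}
Let $\ell$ be the distance between the two poles of $N_m$. For small $\e>0$, choose a smooth function $s_\e:[0,\infty)\to[0,\ell]$ which is linear near $0$ and satisfies
$$s_\e(0)=0,\qquad s_\e(r)=\ell\ \text{ for }r\ge\e,\qquad0\le rs_\e'(r)\le\e .$$
This is possible because $\int_0^\e dr/r=\infty$. Write $x=(x',z)$ with $x'\in[-\pi,\pi]^3$ and $z\in\T^{d-3}$. Let $u^\e(x)$ be the point at distance $s_\e(|x'|)$ from the north pole, on the meridian $\omega=x'/|x'|$. The map $u^\e:\T^d\to N_m$ is smooth, it has degree $\pm1$ on each torus $\T^3\times\{z\}$, and
$$|\nabla u^\e|^2\le\frac{2+\e^2}{|x'|^2}\,\mathbf 1_{\{|x'|\le\e\}} .$$

\begin{definition}[Choice of the initial data]
We let $\Oc_\e$ be the set of smooth maps $u_0:\T^d\to N_m$ such that, at every point,
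$$\mathrm{dist}(u_0,u^\e)<\e\qquad\text{and}\qquad|\nabla u_0|<|\nabla u^\e|+\e .$$
\end{definition}

This set contains $u^\e$ and is open in the $C^1$ topology. We shall prove the theorem with $\Oc=\Oc_\e$ and $\e$ small.

Let $G^{(3)}_\sigma$ be the heat kernel of $\R^3$. The function $\sigma G^{(3)}_\sigma*(2|\cdot|^{-2})$ is largest at the origin, where it equals $1$. Hence, for $u_0\in\Oc_\e$, $x'\in[-\pi,\pi]^3$ and $\sigma\le2$,
\begin{equation}\label{F0}
F((x,\sigma),\sqrt\sigma)\le(1+C\e)\min\Big\{1,\ \frac{C\e}{\sqrt\sigma},\ \frac{C\sigma}{|x'|^2}\Big\}+C\e\sigma .
\end{equation}
The last term accounts for the perturbation and for the periodic copies of the tube $\{|x'|\le\e\}$.

\begin{lemma}[Blowup]\label{blow}
For $\e$ small, every solution with $u_0\in\Oc_\e$ blows up at a time $T\le C\e^2$, and its entropy is at most $1+C\e$. Its singular points satisfy $|x'|\le C\sqrt T$.
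\end{lemma}

\begin{proof}
We follow the argument of Chen and Ding \cite{CD}. By \eqref{mono} and \eqref{F0}, the entropy on any interval $[0,T)$ of existence with $T\le1$ is at most $1+C\e$. If the solution existed on $[0,1)$, then (R2) and \eqref{F0} would give $|\nabla u(\frac12)|^2\le C\e$. The map $u(\frac12)$ would then be homotopic to a constant, whereas $u_0$ is homotopic to $u^\e$.

So $T<1$, and there is a singular point $X$. At any such point $F(X,\sqrt T)\ge\e_0$, and \eqref{F0} gives the bounds on $T$ and on $x'$.
\end{proof}

\subsection{Trapping.}

\begin{proposition}[Limits at a singular point]\label{trap}
Let $\e_n\to0$, and let $u_n$ be solutions with data in $\Oc_{\e_n}$ and singular points $(x_n,T_n)$. Consider the rescaled flows
$$\tilde u_n(y,s)=u_n(x_n+R_ny,\,T_n+R_n^2s).$$
Assume one of the following:

$(a)$ $R_n/\sqrt{T_n}$ converges to a positive number;

$(b)$ $R_n/\sqrt{T_n}\to0$, and $u_n$ satisfies \eqref{DR} at the scale $2R_n$.

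\noindent Then a subsequence of $\tilde u_n$ converges to some $\Omega_L$, locally smoothly off the spine. Moreover, $\Omega_L$ is the limit map of a limit flow.
\end{proposition}

\begin{proof}
A subsequence defines a limit flow, and $\Theta\le1$ by Lemma \ref{blow}. Since $(x_n,T_n)$ is singular, we have $\Theta(0,R)\ge\e_0$ for all small $R$. If the limit map is a static hedgehog, its spine must therefore contain the origin. It remains to check the other hypotheses of Proposition \ref{rigid}.

\textbf{Case $(b)$.} Here $I=(-\infty,0)$. By \eqref{decay}, $h\circ\tilde u_n\to0$ in $L^1_{loc}$. The bound \eqref{DR} at the scale $2R_n$ passes to the limit, and shows that the limit map carries a defect.

\textbf{Case $(a)$.} We may assume that $R_n=\sqrt{T_n}$, so that $I=(-1,0)$. By Lemma \ref{blow}, $R_n\to0$, and the rescaled axis $\{x'=0\}$ stays at bounded distance from the origin. We may assume that it converges, and we take its limit as $\{y'=0\}$.

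Since $rs_{\e_n}'\le\e_n$, a subsequence of the rescaled initial data converges, locally uniformly off the axis, to the map
$$h=\bar h,\qquad\omega=y'/|y'|,$$
for some constant $\bar h\in[-1,1]$. If $\bar h>0$, Lemma \ref{init} gives $(\bar h-h\circ\tilde u_n)^+\to0$ in $L^1_{loc}$. This contradicts \eqref{decay} on a small cylinder. In the same way $\bar h<0$ is impossible. Thus $\bar h=0$, and Lemma \ref{init}, applied to $h$ and to $-h$, shows that $h\circ\tilde u_n\to0$ in $L^1_{loc}$.

By \eqref{F0} and (R2), the gradients $\nabla\tilde u_n$ are uniformly bounded on $\{\frac12<|y'|<2\}\times[-1,-1+s_0]$, for some $s_0>0$. By \eqref{eq}, the maps $\tilde u_n$ are then equicontinuous up to $s=-1$ on compact subsets of this region. The limit map therefore has degree one on the spheres $|y'|=1$ for $s$ close to $-1$, and it carries a defect.
\end{proof}

\subsection{Proof of Theorem \ref{main}.}

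\noindent- \textit{Proof of $(ii)$.} Suppose that $(ii)$ fails for a sequence $\e_n\to0$, at singular points $(x_n,T_n)$. Choose a scale $R_n\le\sqrt{T_n}/2$ at which \eqref{DR} fails, and which is more than half the supremum of such scales. Along a subsequence, either $(a)$ or $(b)$ of Proposition \ref{trap} holds. So $\tilde u_n$ converges smoothly to some $\Omega_L$ on the compact set appearing in \eqref{DR}. This contradicts the choice of $R_n$.

\medskip
\noindent- \textit{Proof of $(iii)$.} Let $d=3$, and suppose that for a sequence $\e_n\to0$ there are two singular points at distance $R_n>0$. By Lemma \ref{blow}, $R_n\le C\sqrt{T_n}$. By $(ii)$, Proposition \ref{trap} applies at the first point along a subsequence. The limit flow has density at least $\e_0$ at two points of the final time slice which are at distance $1$. Both must lie on the spine, which is a single point. This is a contradiction.

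\medskip
\noindent- \textit{Proof of $(i)$.} Fix $u_0\in\Oc_\e$ and a singular point $X=(x,T)$. Let $t$ be close to $T$, and set $R=\sqrt{T-t}$. By \eqref{DR}, the map $u(t)$ avoids the poles on a two-sphere of radius $R$ centered at $x$, and its $\omega$ component has degree $\pm1$ there. This component cannot extend continuously to the three-dimensional ball bounded by the sphere. Since $u(t)$ is continuous, there is a point $Y=(y,t)$ with
$$|y-x|\le R\qquad\text{and}\qquad|h(Y)|=1 .$$
We have $P_R(Y)\subset P_{2R}(X)$, so \eqref{decay} gives $\fint_{P_R(Y)}|h|\le C((T-t)/T)^{1/4}$. By Proposition \ref{pole},
\begin{equation}\label{last}
\rho(Y)\le C\sqrt{T-t}\,\exp\Big(-c_m\Big(\frac T{T-t}\Big)^{\frac{q-1}4}\Big).
\end{equation}

It remains to convert this into a bound at every time. Let $t_1$ be close to $T$, and let $M=\|\nabla u(t_1)\|_{L^\infty}$. By the Bochner inequality and the maximum principle, the solution exists and satisfies $|\nabla u|\le2M$ up to the time $t=t_1+cM^{-2}$. In particular $t<T$, and $\rho\ge c/M$ on the whole slice at time $t$. The right-hand side of \eqref{last} is decreasing in $t$, hence
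$$M\ge\frac c{\sqrt{T-t_1}}\,\exp\Big(c_m\Big(\frac T{T-t_1}\Big)^{\frac{q-1}4}\Big).$$
Recall that $q=\lfloor m/(2C_*)\rfloor$. With $c_0=1/(16C_*)$ and $m_0$ large, we have $(q-1)/4>c_0m$, and \eqref{rate} follows. This concludes the proof of Theorem \ref{main}.\qed

\appendix
\section{Proof of Proposition \ref{dimred}.}

We call a limit flow $(v_n)$ on $\R^d\times\R$ a \emph{static cone with axis $V$}, where $V$ is a linear subspace of $\R^d$, if its singular set is $V\times\R$ and
$$\p_tv_n\to0,\qquad x\cdot\nabla v_n\to0,\qquad\p_ev_n\to0\ \ (e\in V)\qquad\text{in }L^2_{loc}.$$

\begin{lemma}[Existence of static cones]\label{cone}
Consider a limit flow $(u_n)$ and let $s\ge d-1$. For $\Hc^s$-almost every $X\in S$, there is a static cone, made of rescalings of the $u_n$, such that $\dim V\ge s-2$ and $\Theta\le\theta(X)$. If $h\circ u_n\to0$ in $L^1_{loc}$, the cone can be chosen with the same property.
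\end{lemma}

\begin{proof}
\textbf{Step 1: Tangent flows.} Let $X\in S$ and $r_j\to0$. We rescale $u_{n(j)}$ about $X$ by the factor $r_j$, with $n(j)$ large. Along a subsequence, we obtain a limit flow on $\R^d\times\R$ whose measures $\mu',\nu'$ are limits of the rescalings of $\mu,\nu$. By taking $n(j)$ large enough, we retain any local convergence to zero of $h\circ u_n$, $\p_tu_n$ or $\p_eu_n$.

By the monotonicity and the continuity of $\Theta$,
$$\Theta'\le\theta(X),\qquad\Theta'(0,\cdot)\equiv\theta(X).$$
In particular $0\in S'$. Moreover, every limit point of the rescaled singular sets belongs to $S'$.

\textbf{Step 2: A static tangent flow.} We use the density theorems in \cite[2.10.19]{F}. Since $s>d-2$, for $\Hc^s$-almost every $X\in S$ we have
$$r^{2-d}\,\nu(\{|Y-X|<r\})\to0,\qquad\limsup_{r\to0}\ r^{-s}\,\Hc^s_\infty(S\cap\{|Y-X|\le r\})>0 .$$
Choosing $r_j$ to realize this upper limit, we obtain a tangent flow with $\nu'=0$ and $\Hc^s(S')>0$. Then $\mu'$ is invariant in time, so $S'=\Sigma\times\R$ with $\Hc^{s-2}(\Sigma)>0$. Also $\Theta'((0,t),R)$ is independent of $t$ and $R$. By \eqref{mono}, the radial derivatives tend to zero in $L^2_{loc}$.

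\textbf{Step 3: Splitting.} Suppose that we have a flow as in Step 2 whose derivatives along a subspace $V$ tend to zero; we start with $V=\{0\}$. Then $V\subset\Sigma$. If $y\in\Sigma\setminus V$, take a tangent flow at $(y,0)$. It is again static, and its radial derivatives tend to zero as in Step 2. Its derivatives along $V+\R y$ also tend to zero, because the field $x\cdot\nabla$ becomes $(y+r_jx)\cdot\nabla$ after rescaling and normalization.

As long as $\dim V<s-2$, we have $\Hc^{s-2}(V)=0$. We can then choose $y\notin V$ to be a point of positive upper $\Hc^{s-2}_\infty$ density of $\Sigma$, and keep the property $\Hc^{s-2}(\Sigma)>0$. Once $\dim V\ge s-2$, we continue with arbitrary points of $\Sigma\setminus V$. Each step increases $\dim V$ and does not increase $\sup\Theta$. The process therefore ends with $\Sigma=V$.
\end{proof}

\begin{lemma}[No concentration in codimension two]\label{nocodim2}
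Every static cone has $\dim V\le d-3$.
\end{lemma}

\begin{proof}
By \eqref{slice}, $\dim V\le d-2$. Suppose that equality holds. Write $x=(w,z)\in\R^2\times V$ and $\zeta=(z,t)$, and let
$$f_n(\zeta)=\int_{|w|<2}\big(|\nabla_zv_n|^2+|\p_tv_n|^2\big)\,dw .$$
Then $f_n\to0$ in $L^1_{loc}$. By the weak type maximal inequality for parabolic balls, there are points $\zeta_n$ with $|\zeta_n|<1$ such that
\begin{equation}\label{max}
\sup_{r\le1}\ r^{-d}\int_{|\zeta-\zeta_n|<r}f_n\to0 .
\end{equation}

The function $r\mapsto\max_{|w|\le1}\Theta_n((w,\zeta_n),r)$ is continuous and nondecreasing. It tends to $0$ with $r$, because $v_n$ is smooth. For each fixed $r$ it exceeds $\e_0/2$ when $n$ is large, because $V\times\R$ is singular. So there are $r_n\to0$ at which it equals $\e_0/2$. The maximum is attained at points $w_n$, and $w_n\to0$ since the flow is regular off $V$.

We rescale $v_n$ about $(w_n,\zeta_n)$ by $r_n$. By \eqref{max}, the $z$ and $t$ derivatives of the rescaled flows tend to zero in $L^2_{loc}$. The function $\Theta'$ of the new limit flow is thus independent of $\zeta$, and
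$$\Theta'(\cdot,1)\le\frac{\e_0}2,\qquad\Theta'(0,1)=\frac{\e_0}2 .$$
Hence its singular set is empty. By Lemma \ref{geom}$(iii)$, the rescaled flows subconverge smoothly to a nonconstant harmonic map $v(w)$ with values in one of the manifolds of Lemma \ref{bubble}. Therefore
$$\frac54\ge\lim_{R\to\infty}\Theta'(0,R)=\frac1{4\pi}\int_{\R^2}|\nabla v|^2\ge\frac43,$$
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dimred}]
If $\Hc^{d-1/2}(S)>0$, Lemma \ref{cone} gives a static cone with $\dim V\ge d-2$. This contradicts Lemma \ref{nocodim2}.

Assume now that $m_n$ is constant and that $h\circ u_n\to0$, and take $s=d-1$. For $\Hc^{d-1}$-almost every $X\in S$, the two lemmas give a static cone with $\dim V=d-3$, vanishing height, and $\Theta\le\theta(X)$. Off $V$, it subconverges smoothly to $w(x'/|x'|)$, where $w:\Sp^2\to\Sp^2$ is harmonic. By \eqref{morrey}, its energy measure does not charge $V\times\R$. Since the origin is singular, $w$ is not constant, and \eqref{conedens} gives $\theta(X)\ge|\deg w|\ge1$.
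\end{proof}

\end{document}
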